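\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\epsilon}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\ve}{\vec{e}}
\newcommand{\wl}[1]{\langle #1\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Strong ill-posedness for finite energy data in $BMO^{-1}$]{Strong ill-posedness of the Navier-Stokes equation for finite energy data in $BMO^{-1}$}
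\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a divergence-free field $U\in H^s\cap BMO^{-1}\cap B^{-1}_{\infty,q}$, for all $s<1/2$ and $q>2$, such that no Leray-Hopf solution with datum $U$ is bounded in $B^{-1}_{\infty,\infty}$ near $t=0$. This is impossible if $s=1/2$, or $q=2$, or $U\in VMO^{-1}$. For another datum in $L^2\cap BMO^{-1}$ the $B^{-1}_{\infty,\infty}$ norm of every Leray-Hopf solution exceeds $t^{-1/6+o(1)}$ on a sequence of time intervals, and does not belong to $L^p(0,T)$ for any $p>6$.
\end{abstract}

\maketitle

\section{Introduction}

The local theory of the three-dimensional Navier-Stokes equation in critical spaces covers the data in $VMO^{-1}$, the closure of smooth fields in $BMO^{-1}$. By the theorem of Koch and Tataru \cite{kt}, each of them has a local solution which is continuous in the largest critical space $X=B^{-1}_{\infty,\infty}$. Outside this class continuity may fail. Cheskidov and Shvydkoy \cite{cs} found a finite energy field, lying in $B^{3/r-1}_{r,\infty}$ for $1<r\le\infty$, from which every Leray-Hopf solution is discontinuous in $X$ at $t=0$; see \cite{cs2,cd} for extensions. Their theorem gives a jump of positive size and does not exclude bounded trajectories. The heat flow of their datum has a jump as well.

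Large growth of the norm is known for sequences of smooth data. Norm inflation in $X$ is due to Bourgain and Pavlovi\'c \cite{bp}; see \cite{yoneda,wang} for $B^{-1}_{\infty,q}$ and \cite{luo,cx} for supercritical spaces. The closest result to ours is that of Palasek \cite{palasek}, who constructed smooth data, bounded in $BMO^{-1}$, whose solutions become arbitrarily large in $X$. Those data are not bounded in $L^2$, and each solution is bounded in $X$. The non-uniqueness results \cite{cp,cdp,cly} produce particular solutions which obey the scale-invariant bound $\|u(t)\|_{L^\infty}\lesssim t^{-1/2}$, with $t$ counted from the singular time.

In this note we show that a single finite energy datum in $BMO^{-1}$ may have no bounded trajectory. In Theorem~\ref{t-main} we construct a field
$$
U\in BMO^{-1}\cap\bigcap_{q>2}B^{-1}_{\infty,q}\cap\bigcap_{s<1/2}H^s
$$
such that no weak solution in the energy class, with or without the energy inequality, belongs to $L^\infty(0,T;X)$ for any $T>0$. None of the three conditions on $U$ can be taken to its endpoint $VMO^{-1}$, $q=2$, $s=1/2$. As a consequence we determine all Besov spaces in which every finite energy datum has a solution continuous in $X$ at $t=0$ (Corollary~\ref{c-class}).

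The growth can be made to follow a power law. In Theorem~\ref{t-rate} we find, for each $0\le s<1/2$, a datum in $H^s\cap BMO^{-1}$ for which all Leray-Hopf solutions satisfy
$$
\|u(t)\|_X\ge t^{-\frac{1-2s}{6+4s}+o(1)}
$$
on a sequence of intervals $[t_i,2t_i]$ with $t_i\to0$. For $s=0$ this rules out $L^p(0,T;X)$ for all $p>6$, and we also get $\|u(t)\|_{L^\infty}\ge t^{-2/3+o(1)}$. No exponent larger than $(1-2s)/4$ is possible (Proposition~\ref{p-upper}), and every Leray-Hopf solution lies in $L^4(0,T;X)$. We have not been able to close this gap, so the range $4<p\le6$ remains open.

The growth comes from an inverse cascade in the vertical velocity, which behaves like a passive scalar. Horizontal shear flows with alternating directions move it from a frequency $A\la$ down to $\la$ while losing only a factor $A^{o(1)}$ of its amplitude. The shears are large in $X$, but they interact weakly because their wave vectors lie on the coordinate axes (Lemma~\ref{l-symbol}). The same estimate lets us confine the flow to a needle of width about $\la^{-1}$ and length about $A\la^{-1}$. Its energy is about $A^3/\la$, which explains the exponent $1/6$.

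Several ingredients are borrowed. The shears are generated from bounded data by the repeated squaring of \cite{palasek,cp}. Smallness in $B^{-1}_{\infty,q}$ comes from spreading a stress over many frequencies, as in \cite{bp,yoneda,cly}; combining the two devices was suggested in \cite{palasek}. Unmixing of an almost passive component appears in \cite{luo}, and multiscale alternating shears are familiar from scalar transport, see \cite{av}. We handle the slow vertical variable by a solution-dependent radius of analyticity as in \cite{cgp}, in Fourier norms modelled on \cite{ll}. The weight $e^{\sqrt t|\xi|}$ is used as in \cite{lr}.

We work on $\T^3=(\R/2\pi\Z)^3$ with unit viscosity. Velocity fields are real, divergence-free and of zero mean. We write $\xi_h=(\xi_1,\xi_2,0)$, $\xi^\perp=(-\xi_2,\xi_1,0)$ and $\n^\perp=(-\p_2,\p_1,0)$. The Leray projection is $\PP$, and its symbol is $P(\xi)$. We use the standard relations
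$$
\|f\|_{B^{-1}_{\infty,q}}\sim\big\|\sqrt t\,\|e^{t\Delta}f\|_{L^\infty}\big\|_{L^q(dt/t)},\qquad \|f\|_{BMO^{-1}}\lesssim\|\cG f\|_{L^\infty},
$$
where $\cG f(x)=(\int_0^\infty|e^{t\Delta}f(x)|^2dt)^{1/2}$. Unless stated otherwise, the constants $c$, $C$ and those implied by $\lesssim$ are absolute.

\section{Strong ill-posedness of NSE}

We write the equation as
\begin{equation}\label{nse}
u_t+\PP\diver(u\otimes u)=\Delta u,
\end{equation}
or $u=e^{t\Delta}u(0)+\cN(u,u)$, where $\diver(u\otimes v)=\sum_i\p_i(u_iv)$ and
$$
\cN(u,v)(t)=-\int_0^te^{(t-t')\Delta}\PP\diver(u\otimes v)\,dt'.
$$
A weak solution is a distributional solution in $C_w([0,T];L^2)\cap L^2(0,T;H^1)$. It is a Leray-Hopf solution if $\|u(t)\|_{L^2}^2+2\int_0^t\|\n u\|_{L^2}^2\le\|u(0)\|_{L^2}^2$ for all $t$. If $u$ is a Leray-Hopf solution and $v$ is a smooth solution, the weak-strong estimate (see \cite{serrin}) says that $y=u-v$ satisfies
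\begin{equation}\label{ws}
\|y(t)\|_{L^2}^2+2\int_0^t\|\n y\|_{L^2}^2\le\|y(0)\|_{L^2}^2\exp\Big(2\int_0^t\|\n v\|_{L^\infty}\Big).
\end{equation}

Our data are sums of smooth blocks $w$, which we now define. Let $m$ be a large integer and put
$$
n=2^m,\quad \e=2^{-n^3},\quad K=2^{n^5},\quad \La=K^{m^2},\quad J=5m,\quad N=n+6m-1.
$$
We will use without comment that, for any fixed $C$ and large $m$,
$$
C^{n^2}\le\e^{-1},\qquad \e^{-Cn}\le K,\qquad K^{Cm}\le\La,\qquad \La^{Cm}\le K^{n/m}\le e^{K/C}.
$$
The second parameter is a power of two $\nu$ with $K\le\nu\le K^{n^2}$. Set
$$
\mu=\La^2K^n\nu,\qquad \la_j=K^j\La\mu\quad(0\le j\le n),\qquad \la_{n+i}=\La^i\la_n\quad(i\ge1).
$$
Thus
\begin{equation}\label{scales}
\mu=\la_0/\La,\qquad \nu\la_n=\la_0^2/\La^3.
\end{equation}
We choose horizontal wave vectors $k_1,\dots,k_N$. For $j\le n$ let $k_j=\la_j\ve_1$ if $j$ is even and $k_j=\la_j\ve_2$ if $j$ is odd. For $i\geq 1$ let $k_{n+i}=\la_{n+i}(\ve_1+\ve_2)$ if $\min(i,J)$ is odd and $k_{n+i}=\la_{n+i}\ve_1$ otherwise. Put $\kappa_j=k_1+\dots+k_j$.

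We measure a frequency $\xi\in\Z^3$ by the number of wave vectors needed to write it:
$$
\wl\xi=1+\min\Big\{\sum_{j=1}^N|l_j|+\frac{|z_h|}\mu+\frac{|z_3|}\nu:\ \xi=\sum_{j=1}^Nl_jk_j+z,\ l_j\in\Z\Big\}.
$$
This function is subadditive, and $|\xi_3|\le\nu\wl\xi$. Fix a minimizing representation of each $\xi$. The level of $\xi$ is the largest $j$ with $l_j\ne0$, or $0$ if there is none. If $\xi$ has level $j$, then $|\xi|\le2\la_j\wl\xi$. If moreover $j\ge1$, then $|\xi-l_jk_j|\le2\la_{j-1}\wl\xi$, and so
\begin{equation}\label{level}
|\xi|\ge\la_j/2\qquad\text{provided}\qquad\wl\xi\le\la_j/(4\la_{j-1}).
\end{equation}

Partition $\Z^3$ into the horizontal boxes $Q=(\mu l+[0,\mu)^2)\times\{l_3\}$, $l\in\Z^2$, $l_3\in\Z$. For a function $F$ on $\Z^3$ let
$$
[F]=\mu\sum_Q\|F\|_{\ell^2(Q)}.
$$
A translate of a box, and also a sum of two boxes, is covered by four boxes. The Cauchy-Schwarz inequality therefore gives
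\begin{equation}\label{conv}
\begin{gathered}
\|F\|_{\ell^1}\le[F],\qquad [F*G]\le4[F]\|G\|_{\ell^1},\\
\mu^2\sum_Q\|F*G\|_{\ell^\infty(Q)}\le4[F][G].
\end{gathered}
\end{equation}
Define $\|f\|_{\cS_j}=[e^{3\wl\xi+|\xi|/\la_j}|\hat f|]$, and let $\|f\|_{\cA_j}$ be the $\ell^1$ norm of the same sequence. Then $\cA_j$ is a Banach algebra and $\|fg\|_{\cS_j}\le4\|f\|_{\cS_j}\|g\|_{\cA_j}$.

The block is localized by the function
$$
\chi(x)=F_{\mu/n^6}(x_1)F_{\mu/n^6}(x_2)F_{\nu/n^6}(x_3),\qquad F_L(y)=\Big(\frac{\sin(Ly/2)}{L\sin(y/2)}\Big)^2 .
$$
The Fourier coefficients of any power of $F_L$ are nonnegative, sum to $1$, and have $\ell^2$ norm at most $L^{-1/2}$. For $1\le l\le n^6$ the spectrum of $\chi^l$ lies in $\{|\xi_1|,|\xi_2|\le\mu,\ |\xi_3|\le\nu\}$. Hence
\begin{equation}\label{chi}
\|\chi^l\|_{\cS_0}\lesssim n^6,\qquad 0\le\chi\le1,\qquad\|\chi\|_{L^1}\lesssim n^{18}\mu^{-2}\nu^{-1}.
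\end{equation}

Starting from $h_0=\e K\sum_{j=2}^n\cos(k_j\cdot x)$, define for $1\le i\le J$
$$
\alpha_i^2=16\|h_{i-1}\|_{\cA_{n+i-1}},\qquad f_i=(\alpha_i^2+8h_{i-1})^{1/2},\qquad h_i=f_i\cos(k_{n+i}\cdot x).
$$
The binomial series gives $\|f_i\|_{\cA_{n+i-1}}\lesssim\alpha_i$, so $\alpha_{i+1}^2\lesssim\alpha_i$. Since $\alpha_1^2\le K$ and $K^{2^{-J}}=2$, we obtain
\begin{equation}\label{fi}
\|f_i\|_{\cA_{n+i-1}}\lesssim\alpha_i\lesssim K^{2^{-i}},\qquad\|f_J\|_{\cA_{n+J-1}}\lesssim1.
\end{equation}
Finally, let
$$
Y=\e\curl\big(\chi\sin(\kappa_n\cdot x)\ve_2\big),\qquad w=Y+\frac1{\sqrt m}\sum_{j=n+J}^N\n^\perp\big(\chi f_J\cos(k_j\cdot x)\big).
$$

\begin{lemma}\label{l-data}
For large $m$ and all $2\le q\le\infty$, $0\le s\le1/2$, $0\le\sigma\le2$ we have
\begin{gather*}
\cG w\le C\chi+1/m,\qquad\|w\|_{B^{-1}_{\infty,q}}\lesssim m^{1/q-1/2},\\
\|w\|_{H^s}^2\le\La^{20m}K^{n(3+2s)}\la_0^{2s-1},\qquad\|w\|_{B^\sigma_{1,\infty}}\le\La^{20m}K^{4n}\la_0^{\sigma-2}.
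\end{gather*}
\end{lemma}

\begin{proof}
The map $\xi\mapsto\xi e^{-t|\xi|^2}$, with values in $L^2(dt)$, is bounded and has derivative $O(1/|\xi|)$. So it changes by $O(|z|/|k|)$ between $k$ and $k+z$. In each term of $w$ we freeze this symbol at the wave vectors $\pm\kappa_n$ or $\pm k_j$. By \eqref{chi} and \eqref{fi} this gives $|e^{t\Delta}w(x)|\le C\chi(x)\Gamma(t)+\Gamma_1(t)$, where
$$
\Gamma(t)=\e\la_ne^{-t\la_n^2}+\frac1{\sqrt m}\sum_{j=n+J}^N\la_je^{-t\la_j^2},\qquad\|\Gamma_1\|_{L^2(dt)}\lesssim\frac{mn^6}\La.
$$
The sum has $m$ lacunary terms, so $\|\Gamma\|_{L^2}\lesssim1$ and $\sqrt t\,\Gamma\lesssim m^{-1/2}$. This proves the bound on $\cG w$ and the case $q=2$. Next,
$$
t\|e^{2t\Delta}w\|_{L^\infty}^2\le\int_t^{2t}\|e^{t'\Delta}w\|_{L^\infty}^2dt'\lesssim1/m,
$$
which is the case $q=\infty$. The other $q$ follow by H\"older's inequality.

The Leibniz rule and Bernstein's inequality for $\chi$ give $\|\n^lw\|_{L^r}\lesssim m\la_N^{l+1}\|\chi\|_{L^1}^{1/r}$ for $l\le2$ and $r=1,2$. It remains to interpolate, using $\la_N\le\La^{6m}K^n\la_0$ and $\mu^{-2}\nu^{-1}=\La^5K^n\la_0^{-3}$.
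\end{proof}

The next statement is proved in Sections~\ref{s-gen} and \ref{s-casc}.

\begin{proposition}\label{p-block}
Let $\bar U$ be a velocity field which is a trigonometric polynomial. For $m\ge m_0(\bar U)$ and every admissible $\nu$, equation \eqref{nse} has a smooth solution on $[0,2\la_1^{-2}]$ with $u(0)=\bar U+w$, and
$$
\sqrt t\,\|e^{t\Delta}u(t)\|_{L^\infty}\ge2K^{n-2}\qquad\text{for }\la_1^{-2}\le t\le2\la_1^{-2}.
$$
\end{proposition}

We can now state and prove the main results.

\begin{theorem}\label{t-main}
There is a velocity field $U\in BMO^{-1}$ which belongs to $B^{-1}_{\infty,q}$ for all $q>2$ and to $B^\sigma_{r,1}$ for all $1\le r\le\infty$, $\sigma<3/r-1$, with the following property. For every $T>0$, no weak solution of \eqref{nse} with $u(0)=U$ belongs to $L^\infty(0,T;B^{-1}_{\infty,\infty})$.
\end{theorem}

\begin{theorem}\label{t-rate}
Let $0\le s<1/2$ and $p_s=(6+4s)/(1-2s)$. There are a velocity field $U\in H^s\cap BMO^{-1}\cap\bigcap_{q>2}B^{-1}_{\infty,q}$ and sequences $t_i\to0$, $\gamma_i\to1/p_s$ such that every Leray-Hopf solution on $[0,2t_i]$ with $u(0)=U$ satisfies
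$$
\|u(t)\|_{B^{-1}_{\infty,\infty}}\ge t^{-\gamma_i},\qquad\|u(t)\|_{L^\infty}\ge t^{-1/2-\gamma_i}\qquad\text{for }t_i\le t\le2t_i .
$$
In particular, no Leray-Hopf solution with $u(0)=U$ belongs to $L^p(0,T;B^{-1}_{\infty,\infty})$ for any $p>p_s$ and $T>0$.
\end{theorem}

The proof gives a little more. For any trigonometric polynomial velocity field $U_0$ and any $\delta>0$, the datum can be chosen $\delta$-close to $U_0$ in $H^s\cap B^{-1}_{\infty,2+\delta}$, with $\|U-U_0\|_{BMO^{-1}}$ bounded by an absolute constant. In Theorem~\ref{t-main} this holds for any prescribed $s\in[0,1/2)$.

\begin{proof}[Proof of Theorems~\ref{t-main} and \ref{t-rate}]
For Theorem~\ref{t-main} take $\nu=K^{n^2}$. By Lemma~\ref{l-data}, $w\to0$ as $m\to\infty$ in $H^s$ for each $s<1/2$ and in $B^\sigma_{1,\infty}$ for each $\sigma<2$. For Theorem~\ref{t-rate} choose $\nu$ so that $\la_0$ is the first power of two exceeding $K^{n(p_s/2+1/m)}$. This is admissible for large $m$, and
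\begin{equation}\label{rate}
\|w\|_{H^s}^2\le\La^{20m}K^{-n(1-2s)/m}\to0,\qquad\frac{\log K^{n-2}}{\log\la_1^2}\to\frac1{p_s}.
\end{equation}

Fix disjoint open balls $O_i\subset\T^3$ with centers $x_i$, and put $r_0=1$. Suppose that a trigonometric polynomial $U_{i-1}$ and a radius $r_{i-1}>0$ have been chosen. As $m\to\infty$, $\chi\to0$ uniformly away from the origin. So for a large $m=m_i\ge i$ the field $w_i=w(\cdot-x_i)$ satisfies
\begin{equation}\label{wi}
\begin{gathered}
\|w_i\|_{L^2}<r_{i-1}/2,\qquad\|w_i\|_{H^s}+\|w_i\|_{B^{-1}_{\infty,2+\delta/i}}<2^{-i}\delta,\\
\sup(\cG w_i-C\mathbf 1_{O_i})<2^{-i}.
\end{gathered}
\end{equation}
For Theorem~\ref{t-main} we also require $\|w_i\|_{B^{2-1/i}_{1,\infty}}<2^{-i}$. We take $m_i$ large enough for Proposition~\ref{p-block} to apply with $\bar U=U_{i-1}(\cdot+x_i)$, and denote by $t_i$ and $M_i$ the corresponding values of $\la_1^{-2}$ and $K^{n-2}$. By \eqref{ws}, there is an open $L^2$-neighborhood of $U_{i-1}+w_i$ such that all Leray-Hopf solutions with data in it satisfy
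\begin{equation}\label{burst}
\sqrt t\,\|e^{t\Delta}u(t)\|_{L^\infty}\ge M_i\qquad\text{for }t_i\le t\le2t_i.
\end{equation}
Replace the smooth field $w_i$ by a partial sum of its Fourier series, so long that the strict inequalities above persist and $U_i=U_{i-1}+w_i$ lies in this neighborhood. Then choose $r_i\le r_{i-1}/2$ so that the neighborhood contains the closed ball of radius $r_i$ about $U_i$.

These balls are nested, so \eqref{burst} holds for all $i$ and all Leray-Hopf solutions with datum $U=\lim U_i$. By \eqref{wi}, $U\in H^s\cap B^{-1}_{\infty,q}$ for all $q>2$, and $\cG(U-U_0)\le C+1$. The left side of \eqref{burst} is bounded both by $C\|u(t)\|_X$ and by $\sqrt t\,\|u(t)\|_{L^\infty}$. In view of \eqref{rate}, this proves Theorem~\ref{t-rate}.

In the setting of Theorem~\ref{t-main} we have $U\in B^\sigma_{1,\infty}\cap X$ for all $\sigma<2$. H\"older's inequality on dyadic blocks gives the stated Besov regularity. Suppose a weak solution with datum $U$ lies in $L^\infty(0,T;X)$. The refined Sobolev inequality $\|u\|_{L^4}^2\lesssim\|u\|_X\|\n u\|_{L^2}$ of \cite{gmo} gives $u\in L^4(0,T;L^4)$. By Lions' theorem \cite{lions}, such a solution satisfies the energy equality. Hence \eqref{burst} applies for large $i$, which is a contradiction since $M_i\to\infty$.
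\end{proof}

\begin{corollary}\label{c-class}
Let $\sigma\in\R$ and $1\le r,q\le\infty$. Every velocity field $U\in L^2\cap B^\sigma_{r,q}$ has a Leray-Hopf solution with $u(t)\to U$ in $X$ as $t\to0$ if and only if one of the following holds:
$$
\sigma>\tfrac3r-1;\qquad\sigma=\tfrac3r-1,\ r<\infty,\ q<\infty;\qquad\sigma=-1,\ r=\infty,\ q\le2.
$$
\end{corollary}

\begin{proof}
In these cases $B^\sigma_{r,q}\subset VMO^{-1}$. On a short interval the solution of \cite{kt} is then the limit in $L^\infty_tX$ of the smooth solutions with mollified data. So it is a Leray-Hopf solution and is continuous in $X$.

Theorem~\ref{t-main} covers all other cases except $\sigma=3/r-1$, $r<\infty$, $q=\infty$, which for $r>1$ is the theorem of \cite{cs}. For any $r\ge1$ one can take $\hat U(\xi)=|\xi|^{-2}P(\xi)\ve_1$. This field lies in $L^2\cap B^2_{1,\infty}$ but not in the closure of $H^1$ in $X$, whereas $u(t)\in H^1$ for almost every $t$.
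\end{proof}

The following bound shows that $1/p_s$ in Theorem~\ref{t-rate} cannot be replaced by a number larger than $(1-2s)/4$.

\begin{proposition}\label{p-upper}
If $U\in H^s\cap X$ with $0\le s<1/2$, then every Leray-Hopf solution with datum $U$ satisfies $\int_0^t\|u\|_X^4\le C_Ut^{2s}$ for small $t$.
\end{proposition}

\begin{proof}
Here constants depend on $U$. Let $U^L$ be a smooth truncation of $U$ at frequency $L$, so that $\|U^L\|_{L^\infty}\lesssim L$ and $\|U-U^L\|_{L^2}\lesssim L^{-s}$. By the classical $L^\infty$ theory, the solution $v$ with datum $U^L$ is smooth on $[0,cL^{-2}]$, with $\|v\|_{L^\infty}+\sqrt t\,\|\n v\|_{L^\infty}\lesssim L$. Since $\PP\diver$ maps $L^\infty$ to $X$, we have $\|v\|_X\lesssim1$ there. By \eqref{ws}, $u-v$ is $O(L^{-s})$ in $L^4_tH^{1/2}\subset L^4_tX$. Take $t=cL^{-2}$.
\end{proof}

\section{Generation of shear flows}\label{s-gen}

In this section we show that, in a very short time, the waves in $w$ produce the shears described by $h_0$ and leave $Y$ unchanged. We use the norms
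$$
\|v\|_\rho=[e^{\rho\wl\xi}|\hat v|],\qquad\|v\|_{j,\rho}=[e^{\rho\wl\xi}|\hat v|/\phi_j],\qquad\phi_j(\xi)=\la_0+\min(|\xi|,\la_j).
$$
Note that $|\xi|/\phi_j\le1+|\xi|/\la_j$, and that $\|\cdot\|_{j,\rho}$ is nonincreasing in $j$.

\begin{lemma}\label{l-step}
Let $n<j\le N$, $2\le\rho\le3$ and $\La^{-1/4}\le\delta\le K^{-5}$. Let $f$ and $V=\curl\Psi$ be real, with $\|f\|_{\cS_{j-1}}+\|\Psi\|_{\cS_{j-1}}\le K$. Put $\ve=k_j/|k_j|$, $F=f^2\,\ve^{\,\perp}\otimes\ve^{\,\perp}$ and $\tau=K^2\la_j^{-2}$. If a velocity field $u_0$ satisfies
$$
\|u_0-\n^\perp(f\cos(k_j\cdot x))-V\|_{j,\rho}\le\delta,
$$
then \eqref{nse} has a smooth solution on $[0,\tau]$ with datum $u_0$, and
\begin{equation}\label{step}
\|u(\tau)+\tfrac14\PP\diver F-V\|_{j-1,\rho-1/n}\le K^8\delta.
\end{equation}
\end{lemma}

\begin{proof}
Write $\la=\la_j$, $k=k_j$ and $\xi'=\xi-(\xi\cdot\ve)\ve$. We claim that
\begin{gather}
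\la|\xi'|\lesssim\La^{-1/2}(|\xi|^2+\la^2\wl\xi),\label{trans}\\
|\xi|\le2\la_{j-1}\wl\xi\quad\text{if }|\xi|<\la/2.\label{low}
\end{gather}
Both are clear if $\wl\xi>\La/4$. Otherwise we apply \eqref{level}. If the level of $\xi$ exceeds $j$, then $|\xi|\ge\La\la/2$, and if it does not, then $|\xi'|\le2\la_{j-1}\wl\xi$. This gives \eqref{trans}. Also $|\xi|<\la/2$ forces the level to be less than $j$, which gives \eqref{low}.

For $a\in\mathbb C^3$ let $|a|_*=|a|+\delta^{-1}|a\cdot\ve|$. We have $|a\cdot\xi|\le(\delta|\xi|+|\xi'|)|a|_*$ and $|\ve\cdot P(\xi)b|\le|b||\xi'|/|\xi|$. By \eqref{trans},
$$
|(a\cdot\xi)P(\xi)b|_*\lesssim(\delta|\xi|+\delta^{-1}|\xi'|)|a|_*|b|_*\lesssim\frac\delta\la(|\xi|^2+\la^2\wl\xi)|a|_*|b|_*.
$$
Put $\rho(t)=\rho-t/(2n\tau)$ and
$$
\|u\|_E=\Big[\sup_{0\le t\le\tau}e^{\rho(t)\wl\xi+\sqrt t|\xi|}|\hat u(\xi,t)|_*\Big].
$$
The exponent is subadditive in $\xi$, and $(\sqrt t-\sqrt{t'})|\xi|\le\frac12+\frac12(t-t')|\xi|^2$. Integrating in time and using \eqref{conv}, we find that the norm of $\cN$ on $E$ is at most
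$$
C\sup_\xi\frac{\delta\la^{-1}(|\xi|^2+\la^2\wl\xi)}{|\xi|^2+\wl\xi/(n\tau)}\lesssim\frac{\delta nK^2}\la.
$$

Let $W=-k^\perp f\sin(k\cdot x)$. Then $W\cdot\ve=0$, $\|W\|_\rho\lesssim K\la$, and $\|u_0-W\|_\rho\lesssim K\la_{j-1}+\delta\la\lesssim\delta\la$. Hence $\|e^{t\Delta}u_0\|_E\lesssim K\la$. Since $\delta nK^3$ is small, the contraction principle gives a smooth solution with
$$
\|u\|_E\lesssim K\la,\qquad\|\cN(u,u)\|_E\lesssim\delta nK^4\la.
$$
The function $e^{-t|\xi|^2}$ has Lipschitz constant at most $\sqrt t$, so
$$
\|e^{t\Delta}W-e^{-t|k|^2}W\|_\rho\lesssim\la\sqrt\tau\|\n f\|_\rho\lesssim K^2\la/\La\le\delta\la.
$$
Altogether, with $\rho'=\rho-1/(2n)$ and $0\le t\le\tau$,
\begin{equation}\label{stress}
\|u\otimes u-e^{-2t|k|^2}W\otimes W\|_{\rho'}\lesssim\delta nK^5\la^2.
\end{equation}

From here on errors are measured in the norm of \eqref{step}. On the frequencies $|\xi|\ge\la/2$ each of the three terms in \eqref{step} is $O(\delta)$. Indeed, the bound in $E$ gives $O(K\La e^{-K/2})$ for $u(\tau)$, and the bounds in $\cS_{j-1}$ give $O(K^2e^{-\La/4})$ for the other two.

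On the frequencies $|\xi|<\la/2$ we have, by \eqref{low},
$$
(|\xi|+\phi_j)/\phi_{j-1}\lesssim\wl\xi\lesssim ne^{\wl\xi/(2n)}.
$$
Thus the initial error contributes $O(n\delta)$ to $e^{\tau\Delta}u_0$. The wave $\n^\perp(f\cos(k\cdot x))$ contributes $O(nKe^{-\La/2})$, and $e^{\tau\Delta}V-V=O(\sqrt\tau K\la_{j-1})=O(\delta)$. In the nonlinear term we use \eqref{stress} and
$$
W\otimes W=\tfrac12|k|^2F\,(1-\cos(2k\cdot x)).
$$
The part of $F\cos(2k\cdot x)$ with $|\xi|<\la/2$ is $O(K^2e^{-\La})$ in $\|\cdot\|_\rho$. So on these frequencies
$$
\cN(u,u)(\tau)=-\PP\diver\int_0^\tau\tfrac12|k|^2e^{-2t|k|^2}e^{(\tau-t)\Delta}F\,dt+O(n^2K^7\delta).
$$
The integral multiplies $\hat F$ by $\frac14+O(\sqrt\tau|\xi|+e^{-K^2})$. Replacing this factor by $\frac14$ costs $O(K^3/\La)$, and \eqref{step} follows.
\end{proof}

Put $\chi_i=\chi^{2^{J-i}}$ for $0\le i\le J$. Thus $\chi_J=\chi$, $\chi_i^2=\chi_{i-1}$ and $\chi_0=\chi^{n^5}$.

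\begin{lemma}\label{l-gen}
For $m\ge m_0(\bar U)$ the solution with datum $\bar U+w$ is smooth up to a time $t_*\le2K^2\la_{n+1}^{-2}$ at which $\|u(t_*)-v_0\|_{n,2}\le K^{-5}$. Here, for a certain choice of signs,
$$
v_0=Y+\e K\sum_{j=2}^n\pm\n^\perp\big(\chi_0\cos(k_j\cdot x)\big).
$$
\end{lemma}

\begin{proof}
Let $1\le i\le J$ and $\ve=k_{n+i}/|k_{n+i}|$. The function $\chi_{i-1}h_{i-1}$ is a wave $g\cos(k\cdot x)$, or a sum of $n-1$ such waves if $i=1$. In each of them $k$ makes the angle $\pi/4$ with $\ve$. For one choice of sign, the symbol
$$
\Sigma(\xi)=2(\xi\cdot\ve^{\,\perp})P(\xi)\ve^{\,\perp}\pm\xi^\perp
$$
therefore vanishes at $k$ and $-k$. It is homogeneous of degree one and Lipschitz. Considering separately $|\xi|\ge|k|/2$ and $|\xi|<|k|/2$, we get $|\Sigma(\xi)|/\phi_{n+i-1}(\xi)\lesssim|z|/|k|$ for $\xi=\pm k+z$. By \eqref{chi} and \eqref{fi}, $\|\n g\|_3\lesssim K|k|/\La$.

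Now $\frac14(\chi_if_i)^2=\frac14\alpha_i^2\chi_{i-1}+2\chi_{i-1}h_{i-1}$, and $|\xi|/\phi_{n+i-1}\lesssim1/\La$ on the spectrum of $\chi_{i-1}$. Hence
\begin{equation}\label{convert}
\big\|\tfrac14\PP\diver\big((\chi_if_i)^2\,\ve^{\,\perp}\otimes\ve^{\,\perp}\big)+\n^\perp(\chi_{i-1}\tilde h_{i-1})\big\|_{n+i-1,3}\le K^2/\La,
\end{equation}
where $\tilde h_{i-1}$ is $h_{i-1}$ with each wave multiplied by its sign.

We apply Lemma~\ref{l-step} and \eqref{convert} for $j=N,N-1,\dots,n+1$, starting with $\rho=3$ and $\delta=\La^{-1/4}$. The field $\bar U$ is the initial error, since $\|\bar U\|_{N,3}\le C(\bar U)\mu/\la_0\le\La^{-1/4}$. The vectors $k_j$ with $j\ge n+J$ are parallel. For these $j$ we take $f=m^{-1/2}\chi f_J$ and
$$
V=Y+\sum_{n+J\le l<j}\n^\perp(f\cos(k_l\cdot x))+\frac{N-j}m\n^\perp(\chi_{J-1}\tilde h_{J-1}).
$$
After these $m$ steps the main term is $Y+\n^\perp(\chi_{J-1}\tilde h_{J-1})$. For $j=n+i$ with $i<J$ we take $f=\pm\chi_if_i$ and $V=Y$.

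The hypotheses on $f$ and $\Psi$ hold by \eqref{chi}, \eqref{fi} and $\wl{\kappa_n}\le n+1$. Each step multiplies $\delta$ by at most $2K^8$ and lowers $\rho$ by $1/n$. There are fewer than $6m$ steps, and $(2K^8)^{6m}\La^{-1/4}\le K^{-5}$. So all steps are legitimate, and the lemma follows.
\end{proof}

\section{Inverse cascade}\label{s-casc}

The vertical velocity will now become much larger than the horizontal one, so we weigh them differently. Put $\Theta=\la_n/K$, $\la_*=K^2\la_n$, and
$$
\phi(\xi)=\la_0+\min(|\xi|,\la_*),\qquad|a|_\xi=\frac{|a_h|}{\phi(\xi)}+\frac{|a_3|}\Theta,\qquad d(\xi)=|\xi|^2+\la_1^2.
$$
In these norms every interaction gains a factor $1/K$, at the cost of one power of $\wl\cdot$, except at very low output frequencies.

\begin{lemma}\label{l-symbol}
Let $\xi=\eta+\zeta\ne0$, and let $a,b\in\mathbb C^3$ satisfy $a\cdot\eta=b\cdot\zeta=0$ and $|a|_\eta,|b|_\zeta\le1$. Put $D=d(\eta)\wl\zeta+d(\zeta)\wl\eta$. Then
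\begin{align}
|a\cdot\xi|&\lesssim D/K,\label{sym1}\\
|(a\cdot\xi)(P(\xi)b-b)_3|&\lesssim\Theta D/\La,\label{sym2}\\
|(a\cdot\xi)P(\xi)b|_\xi&\lesssim\omega(\xi)D,\qquad\omega(\xi)=\frac1K+\frac\mu{\La^2|\xi|}.\label{sym3}
\end{align}
\end{lemma}

\begin{proof}
We first dispose of the terms with a vertical derivative. Let $d_-=\min(d(\eta),d(\zeta))$ and $L=\sqrt{d_-}/\la_0\ge1$. Since $d_-\wl\xi\le D$, \eqref{scales} gives
\begin{equation}\label{vert}
\Theta|\xi_3|L^2\le D/\La^3,\qquad\Theta|\zeta_3|\le D/\La^3.
\end{equation}
The left side of \eqref{sym2} is at most $|\xi_3||a||b|\lesssim K^6\Theta^2|\xi_3|$, which proves \eqref{sym2}. Next,
$$
(P(\xi)b)_h=|\xi|^{-2}\big((b\cdot\xi^\perp)\xi^\perp+\xi_3^2b_h-\xi_3b_3\xi_h\big).
$$
Consequently,
\begin{multline}\label{hor}
|(a\cdot\xi)(P(\xi)b)_h|\le\frac{|a_h\cdot\xi||b\cdot\xi^\perp|}{|\xi|}\\
+|\xi_3|\Big(|a_h||b_h|+|a_3||b_h|+|a_h||b_3|+\frac{|a_3b_3\xi_3|}{|\xi|}\Big).
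\end{multline}
For $y\in\{\eta,\zeta\}$ we have $|y|\le|\xi|+\sqrt{d_-}$. Hence $\phi(y)\lesssim L\phi(\xi)$ and $|y|\le L(|\xi|+\la_0)$. So the first three terms in parentheses are $O(K^3\Theta L\phi(\xi))$. For the fourth we use $a_3\eta_3=-a_h\cdot\eta$ and $b_3\zeta_3=-b_h\cdot\zeta$, which give
$$
|a_3b_3\xi_3|\le\Theta\big(|\eta|\phi(\eta)+|\zeta|\phi(\zeta)\big)\lesssim\Theta L^2(|\xi|+\la_0)\phi(\xi).
$$
By \eqref{vert}, the second line of \eqref{hor} is $O(\omega(\xi)D\phi(\xi))$. Since $a\cdot\xi=a\cdot\zeta$, both \eqref{sym1} and \eqref{sym3} will follow once we show that
$$
T_1=|a_h\cdot\zeta|\qquad\text{and}\qquad T_2=\frac{|a_h\cdot\xi||b\cdot\xi^\perp|}{|\xi|\phi(\xi)}
$$
are $O(D/K)$.

From $|\xi|/\phi(\xi)\le1+|\xi|/\la_*$ and $\phi\lesssim\min(\sqrt d,\la_*)$ we get the crude bound
$$
T_1+T_2\lesssim\phi(\eta)\sqrt{d(\zeta)}+\phi(\zeta)\sqrt{d(\eta)}.
$$
It suffices if $\max(\wl\eta,\wl\zeta)\ge K^2/8$, because then $D\gtrsim K\sqrt{d(\eta)d(\zeta)}$. Otherwise $\wl\eta,\wl\zeta,\wl\xi\le K^2/4$. If one of these three frequencies has level above $n$, then $\max(|\eta|,|\zeta|)\ge K\la_*$ by \eqref{level}, and the crude bound suffices again.

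We are left with the case where each $y\in\{\eta,\zeta,\xi\}$ has level at most $n$ and $\wl y\le K^2/4$. Then $\phi(y)=\la_0+|y|$, $|y_3|\le\la_0$ and $\Theta|y_3|\le\la_0^2$. For $i=1,2$ put $\bar y_i=|y_i|+\la_0$. Let $j_i(y)$ be the largest $j$ such that $k_j$ is parallel to $\ve_i$ and occurs in the representation of $y$, or $0$ if there is none. Parallel wave vectors differ in length by a factor of at least $K^2$, so
$$
\tfrac12\la_{j_i(y)}\le\bar y_i\le\la_{j_i(y)}\wl y.
$$
By parity, $j_1(\eta)\ne j_2(\zeta)$ unless both vanish. If $j_1(\eta)>j_2(\zeta)$, then $\bar\zeta_2\le2\bar\eta_1\wl\zeta/K$, and the opposite case is symmetric. If both vanish, then $|\eta_1|\le\mu\wl\eta\le\la_0$ and $|\zeta_2|\le\mu\wl\zeta\le\la_0$. The same applies to the pairs $(\zeta,\eta)$ and $(\xi,\xi)$. We conclude that
\begin{equation}\label{null}
\bar\eta_1\bar\zeta_2+\bar\eta_2\bar\zeta_1\lesssim D/K,\qquad\min(|\xi_1|,|\xi_2|)\lesssim\phi(\xi)\wl\xi/K.
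\end{equation}

Next we show that $|a_2|\lesssim\bar\eta_1$. If $|\eta_2|\le\bar\eta_1$, this follows from $|a_2|\le\phi(\eta)$. Otherwise $\phi(\eta)\lesssim|\eta_2|$, and it follows from $|a_2\eta_2|\le\phi(\eta)|\eta_1|+\la_0^2$. Likewise $|a_1|\lesssim\bar\eta_2$, $|b_2|\lesssim\bar\zeta_1$ and $|b_1|\lesssim\bar\zeta_2$. By \eqref{null},
$$
T_1+|a_1b_2|+|a_2b_1|\lesssim D/K.
$$
If $\phi(\xi)\ge\phi(\zeta)/4$, then $T_2\le4|a_h\cdot\xi|\lesssim T_1+\Theta(|\zeta_3|+|\xi_3|)\lesssim D/K$. If $\phi(\xi)<\phi(\zeta)/4$, then $\phi(\eta)\sim\phi(\zeta)$, so $|a_h||b_h|\lesssim d_-$. The identity
$$
(a_h\cdot\xi)(b\cdot\xi^\perp)=a_1b_2\xi_1^2-a_2b_1\xi_2^2+(a_2b_2-a_1b_1)\xi_1\xi_2
$$
and \eqref{null} now give $T_2\lesssim(D+d_-\wl\xi)/K\lesssim D/K$.
\end{proof}

The singularity of $\omega$ is the reason for taking $\ell^2$ norms on boxes. Put $\omega(0)=0$. On every box $\sum_{\xi\ne0}|\xi|^{-2}\lesssim\log\mu\lesssim n^7$, so $\|\omega\|_{\ell^2(Q)}\lesssim\mu/K$. By \eqref{conv},
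\begin{equation}\label{omega}
[\omega\,(F*G)]\lesssim K^{-1}[F][G].
\end{equation}

We move the origin of time to $t_*$ and work on $I=[0,2\la_1^{-2}]$ with the norms
$$
\|u\|_{Z_\rho}=\sup_I\,[e^{\rho\wl\xi}|\hat u|_\xi]+\int_I[d\,e^{\rho\wl\xi}|\hat u|_\xi]\,dt .
$$
We abbreviate $\|\cdot\|=\|\cdot\|_{Z_0}$, and measure a scalar $\theta$ as the vector $\theta\ve_3$. The functions $d$ and $\wl\cdot$ vary by a bounded factor on each box. In particular,
\begin{equation}\label{heat}
\|y\|\lesssim[|\hat y(0)|_\xi]+\int_I[|\hat g|_\xi]\,dt\qquad\text{if }y_t-\Delta y=g.
\end{equation}
Let $A=e^{3n}\e K$ and $v=e^{t\Delta}v_0$. Since $|a|_\xi\lesssim K|a|/\phi_n(\xi)$, Lemma~\ref{l-gen} and \eqref{chi} give
\begin{equation}\label{start}
[e^{2\wl\xi}|\hat u(0)-\hat v_0|_\xi]\le1,\qquad[e^{2\wl\xi}|\hat u(0)|_\xi]\le A.
\end{equation}

\begin{lemma}\label{l-apriori}
The solution is smooth on $I$. Moreover, $\|u\|_{Z_1}\lesssim A$ and $\|u-v\|\lesssim A^2/K$.
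\end{lemma}

\begin{proof}
Consider a Fourier-Galerkin approximation. Let $G=e^{\rho(t)\wl\xi}|\hat u|_\xi$, where $\rho$ solves
$$
\dot\rho=-C_1K^{-1}[dG],\qquad\rho(0)=2.
$$
As long as $\rho\ge0$, estimate \eqref{sym3} gives, for almost every $t$,
$$
\p_tG+(d+|\dot\rho|\wl\xi)G\le\la_1^2G+C\omega\,\big((dG)*(\wl\cdot G)\big).
$$
Multiply by $G$ and sum over a box $Q$ to obtain a differential inequality for $\|G\|_{\ell^2(Q)}$. Summing these over $Q$ and using \eqref{omega}, we get
$$
\frac{\mathrm d}{\mathrm dt}[G]+c[dG]+c|\dot\rho|[\wl\cdot G]\le\la_1^2[G]+CK^{-1}[dG][\wl\cdot G].
$$
For $C_1=C/c$ the last terms on the two sides cancel. Hence $\sup[G]+\int[dG]\,dt\lesssim A$ and $2-\rho\lesssim A/K$, so $\rho\ge1$ on all of $I$. Since $\wl\xi\ge|\xi|/(2\la_N)$, the approximations are uniformly analytic. They converge to a smooth solution with $\|u\|_{Z_1}\lesssim A$.

By \eqref{sym3}, \eqref{omega} and \eqref{heat}, $\|\cN(u,u)\|\lesssim K^{-1}\|u\|_{Z_1}^2$. Together with \eqref{start} and $A^2\ge K$, this gives the second bound.
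\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-block}]
Existence follows from Lemmas~\ref{l-gen} and \ref{l-apriori}. It remains to follow $\theta=u_3$ from the frequency $\la_n$ down to $\la_1$. Put $R=n^6$ and $\e_1=e^{4n}\e$, so that $RA/K=o(\e_1)$.

Let $\Pi$ be the Fourier projection onto $\{\wl\xi\le R\}$, and let $\Pi_j$ be the projection onto $\{\wl\xi\le R,\ |\xi|\le2R\la_j\}$. By \eqref{level}, the frequencies of $\Pi-\Pi_j$ satisfy $|\xi|\ge\la_{j+1}/2$. For a divergence-free $y$ and a scalar $\vartheta$ define
$$
\cT(y,\vartheta)=-\int_0^te^{(t-t')\Delta}\diver(y\vartheta)\,dt'.
$$
Estimate \eqref{sym1}, in which $b$ plays no role, gives $\|\cT(y,\vartheta)\|\lesssim K^{-1}\|y\|_{Z_{1/2}}\|\vartheta\|_{Z_{1/2}}$, and also
\begin{equation}\label{Tbound}
\|\cT(\Pi y,\Pi\vartheta)\|\lesssim RK^{-1}\|y\|\|\vartheta\|.
\end{equation}
By \eqref{sym2} the pressure contributes $O(A^2/\La)$ to $\theta$. Also $\|u-\Pi u\|_{Z_{1/2}}\lesssim e^{-R/2}A\le1$. Therefore
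\begin{equation}\label{theta}
\|\theta-v_3-\cT(\Pi u,\Pi\theta)\|\lesssim1.
\end{equation}

The principal part of $\Pi_j\theta$ will be
$$
\theta_j=g_j(t)\,\chi\chi_0^{n-j}\cos(\kappa_j\cdot x),\qquad1\le j\le n.
$$
Here $g_n=\e(\kappa_n\cdot\ve_1)e^{-t|\kappa_n|^2}$, and for $j<n$
$$
\dot g_j+|\kappa_j|^2g_j=\mp\tfrac12\e K(k_{j+1}^\perp\cdot\kappa_j)e^{-t\la_{j+1}^2}g_{j+1},\qquad g_j(0)=0.
$$
The sign is opposite to that of the term with wave vector $k_{j+1}$ in $v_0$. Each $g_j$ has constant sign. Moreover $|\kappa_j|\le2\la_j$, $\kappa_n\cdot\ve_1\ge\la_n$ and $|k_{j+1}^\perp\cdot\kappa_j|\ge\la_{j+1}\la_j$. Let $I_j=[\frac12\la_j^{-2},2\la_j^{-2}]$. Restricting Duhamel's integral to $I_{j+1}$, we find $\min_{I_j}|g_j|\ge c\e\min_{I_{j+1}}|g_{j+1}|$. Hence
\begin{equation}\label{g1}
|g_1|\ge(c\e)^n\la_n\qquad\text{on }I_1.
\end{equation}

On the spectrum of $\theta_j$ we have $|\xi|^2=|\kappa_j|^2+O(\mu\la_j)$. With \eqref{heat} this gives $\|v_3-\theta_n\|\le1$, and clearly $\|\theta_n\|\le A$. We claim that for $j<n$
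\begin{equation}\label{freeze}
\|\Pi_j\cT(v,\theta_{j+1})-\theta_j\|\lesssim\La^{-1}\big(K\|\theta_{j+1}\|+\|\theta_j\|\big).
\end{equation}
Only two kinds of products survive the projection $\Pi_j$. The first occurs for $j=n-1$, where $e^{t\Delta}Y$ and $\theta_n$ produce frequencies $|\xi|\lesssim\mu$. Because of the divergence, it contributes $O(A\|\theta_n\|\mu/\la_n)$. In the second, the frequency $\eta=-k_{j+1}+O(\mu)$ of $v$ meets the frequency $\kappa_{j+1}+O(\mu)$ of $\theta_{j+1}$ and produces $\xi=\kappa_j+O(\mu)$, or all signs are reversed. For this product
$$
(\eta^\perp\cdot\xi)e^{-t|\eta|^2}=-(k_{j+1}^\perp\cdot\kappa_j)e^{-t\la_{j+1}^2}+O(\mu\la_{j+1}).
$$
The main term yields exactly $(\p_t+|\kappa_j|^2)\theta_j$, which differs from $(\p_t-\Delta)\theta_j$ by a multiplier of size $O(\mu\la_j)$ acting on $\theta_j$. So \eqref{freeze} follows from \eqref{heat} and \eqref{chi}.

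By \eqref{freeze} and \eqref{Tbound}, $\|\theta_j\|\le\e_1\|\theta_{j+1}\|$. Thus $\|\theta_j\|\le\e_1^{n-j+1}K$, and the right side of \eqref{freeze} is $O(1)$.

Let $E_j=\|\Pi_j\theta-\theta_j\|$. By Lemma~\ref{l-apriori}, $E_n\le\e_1^2K$. For $j<n$ we have $\Pi_jv_3=0$. So \eqref{theta} and \eqref{freeze} give, up to an error of norm $O(1)$,
\begin{multline*}
\Pi_j\theta-\theta_j=\Pi_j\cT(\Pi u,\Pi_{j+1}\theta-\theta_{j+1})+\Pi_j\cT(\Pi u-v,\theta_{j+1})\\
+\Pi_j\cT(\Pi u,(\Pi-\Pi_{j+1})\theta).
\end{multline*}
In the last term the output frequency satisfies $|\xi|\le2R\la_j$, while the frequency of the scalar satisfies $|\zeta|\ge K^2\la_j/2$. So for $|a|_\eta\le1$ we have
$$
|a\cdot\xi|\le\phi(\eta)|\xi|+\Theta\nu R\lesssim RK^{-2}d(\zeta),
$$
and this term has norm $O(RA^2/K^2)=O(1)$. To the first two terms we apply \eqref{Tbound} and Lemma~\ref{l-apriori}. Since $\e_1^{n+1}K\to\infty$, we obtain
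$$
E_j\le\e_1E_{j+1}+\e_1^{n-j+2}K,\qquad\text{and hence}\qquad E_1\le n\e_1^{n+1}K.
$$

We now return to the original time $t\in[\la_1^{-2},2\la_1^{-2}]$, for which $t-t_*\in I_1$, and evaluate $e^{t\Delta}u_3(t)$ at $x=0$. The Fourier coefficients of $\chi\chi_0^{n-1}\cos(\kappa_1\cdot x)$ are nonnegative, sum to $1$, and are supported in $|\xi|\le2\la_1$. By \eqref{g1}, $\theta_1$ contributes at least $e^{-8}(c\e)^n\la_n$ in absolute value. The difference $\Pi_1\theta-\theta_1$ contributes at most
$$
\Theta E_1\le ne^{4n(n+1)}\e^{n+1}\la_n,
$$
and $\theta-\Pi_1\theta$ contributes $O(\Theta A(e^{-R}+e^{-K^2/4}))$. Both errors are $o((c\e)^n\la_n)$. Therefore
$$
\sqrt t\,\|e^{t\Delta}u(t)\|_{L^\infty}\gtrsim(c\e)^n\la_n/\la_1=(c\e)^nK^{n-1}.
$$
Since $(c\e)^nK\to\infty$, the proposition follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{av} S. Armstrong and V. Vicol, \emph{Anomalous diffusion by fractal homogenization}, arXiv:2305.05048.

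\bibitem{bp} J. Bourgain and N. Pavlovi\'c, \emph{Ill-posedness of the Navier-Stokes equations in a critical space in 3D}, J. Funct. Anal. 255 (2008), 2233--2247.

\bibitem{cgp} J.-Y. Chemin, I. Gallagher and M. Paicu, \emph{Global regularity for some classes of large solutions to the Navier-Stokes equations}, Ann. of Math. 173 (2011), 983--1012.

\bibitem{cx} Q. Chen and Y. Xie, \emph{Vortex ring expansion mechanism for strong ill-posedness of the Navier-Stokes equations}, arXiv:2612.03927.

\bibitem{cly} Z. Chen, S. Liu and Z. Yin, \emph{Uniqueness and non-uniqueness of smooth solutions to the incompressible Navier-Stokes equations in critical Besov spaces $\dot B^{-1}_{\infty,q}$}, arXiv:2611.25612.

\bibitem{cd} A. Cheskidov and M. Dai, \emph{Ill-posedness of the Navier-Stokes and magneto-hydrodynamics systems}, arXiv:1510.05733.

\bibitem{cdp} A. Cheskidov, M. Dai and S. Palasek, \emph{Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier-Stokes equations}, preprint, 2025.

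\bibitem{cs} A. Cheskidov and R. Shvydkoy, \emph{Ill-posedness of the basic equations of fluid dynamics in Besov spaces}, Proc. Amer. Math. Soc. 138 (2010), 1059--1067; arXiv:0904.2196.

\bibitem{cs2} A. Cheskidov and R. Shvydkoy, \emph{Ill-posedness for subcritical hyperdissipative Navier-Stokes equations in the largest critical spaces}, arXiv:1212.4207.

\bibitem{cp} M. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier-Stokes equations from critical data}, arXiv:2503.14699.

\bibitem{gmo} P. G\'erard, Y. Meyer and F. Oru, \emph{In\'egalit\'es de Sobolev pr\'ecis\'ees}, S\'eminaire \'Equations aux D\'eriv\'ees Partielles, \'Ecole Polytechnique, 1996--1997.

\bibitem{kt} H. Koch and D. Tataru, \emph{Well-posedness for the Navier-Stokes equations}, Adv. Math. 157 (2001), 22--35.

\bibitem{ll} Z. Lei and F. Lin, \emph{Global mild solutions of Navier-Stokes equations}, Comm. Pure Appl. Math. 64 (2011), 1297--1304.

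\bibitem{lr} P. G. Lemari\'e-Rieusset, \emph{Recent developments in the Navier-Stokes problem}, Chapman \& Hall/CRC, 2002.

\bibitem{lions} J.-L. Lions, \emph{Sur la r\'egularit\'e et l'unicit\'e des solutions turbulentes des \'equations de Navier Stokes}, Rend. Sem. Mat. Univ. Padova 30 (1960), 16--23.

\bibitem{luo} X. Luo, \emph{Sharp norm inflation for 3D Navier-Stokes equations in supercritical spaces}, arXiv:2504.08288.

\bibitem{palasek} S. Palasek, \emph{Arbitrary norm growth in the 3D Navier-Stokes equations}, arXiv:2509.18595.

\bibitem{serrin} J. Serrin, \emph{The initial value problem for the Navier-Stokes equations}, in: Nonlinear Problems, Univ. of Wisconsin Press, 1963, 69--98.

\bibitem{wang} B. Wang, \emph{Ill-posedness for the Navier-Stokes equations in critical Besov spaces $\dot B^{-1}_{\infty,q}$}, Adv. Math. 268 (2015), 350--372.

\bibitem{yoneda} T. Yoneda, \emph{Ill-posedness of the 3D-Navier-Stokes equations in a generalized Besov space near $BMO^{-1}$}, J. Funct. Anal. 258 (2010), 3376--3387.

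\end{thebibliography}

\end{document}
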